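\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\chr}{char}

\title[Line arrangements with only triple points]{Line arrangements with only triple points:\\ uniqueness of the dual Hesse arrangement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex line arrangement with only triple points is either three concurrent lines or the dual Hesse arrangement. This answers a question of Urz\'ua. Equivalently, the affine plane of order three is the only nontrivial Steiner triple system realizable in characteristic zero. The proof rests on a rigidity theorem valid over every field: after rescaling, all three-term relations among the lines have roots of unity of odd order as coefficients. In positive characteristic we deduce that, over any finitely generated field, every sufficiently large arrangement with only triple points comes from a projective space over $\F_2$ or an affine space over $\F_3$.
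\end{abstract}

\maketitle

\section{Introduction}

By the Sylvester--Gallai theorem, a real line arrangement that is not a pencil has a double point. Over $\C$ this fails. The nine lines of the \emph{dual Hesse arrangement}
\[
(x^3-y^3)(y^3-z^3)(z^3-x^3)=0
\]
meet in twelve triple points and nowhere else. Urz\'ua \cite[Question 3]{Urz} asked whether this is the only nontrivial complex arrangement with only triple points. The problem also arises in work on bounded negativity \cite[Section 4]{BDH} and in \cite[Question 11]{HH}. It is the first open problem listed by K\"uhne, Szemberg and Tutaj-Gasi\'nska \cite{KST}.

\subsection*{Previous results}
An arrangement of $n$ lines with only triple points defines a Steiner triple system, so $n\equiv1,3\pmod 6$. Over $\C$, the cases $n=7,13,15$ are excluded by examining all such systems; see Limbos \cite{Lim} and \cite{KST}. The latter paper also excludes the systems of orders $19$ and $21$ that have many automorphisms. Using $4$-manifold topology, Golla \cite{Gol} proved a congruence that forces $n\equiv1,3,9,19\pmod{24}$. The inequalities of Hirzebruch \cite{Hir} and Aceto--Golla \cite{AG} give no upper bound on $n$. To our knowledge, it was not known whether $n$ is bounded.

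In positive characteristic there are two known infinite families. The first, in characteristic $2$, is obtained by projecting $\PP^k(\F_2)$ to a plane \cite{Lim,KST}. As observed in \cite{KST}, it disproves a finiteness conjecture from \cite{DHS}. The second, due to Roulleau \cite{Rou}, realizes the affine spaces over $\F_3$ in characteristic $3$. There is also a sporadic example with $19$ lines over $\F_{11}$ \cite{KST}.

\subsection*{New results}
We answer Urz\'ua's question.

\begin{maintheorem}\label{A}
Over a field of characteristic zero, an arrangement of at least two lines in $\PP^2$ with only triple points either consists of three concurrent lines or is projectively equivalent to the dual Hesse arrangement.
\end{maintheorem}

A complex arrangement that is not a pencil has a double or a triple point \cite{Hir}. Hence \emph{pencils and the dual Hesse arrangement are the only complex arrangements whose intersection points all have the same multiplicity $k\ge3$.}

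We work in the dual plane. A \emph{triple configuration} over a field $K$ is a finite non-collinear set $S\subset\PP^2(K)$ such that every line through two points of $S$ contains exactly three points of $S$. The collinear triples are the \emph{blocks}. They form a Steiner triple system. Throughout, $n=|S|$, and $v_i\in K^3$ is a vector representing $i\in S$.

\begin{maintheorem}\label{B}
Let $S$ be a triple configuration over any field. There is an odd integer $m$, depending only on the underlying Steiner triple system, such that for suitable representatives $v_i$ every block $T=\{i,j,k\}$ satisfies a relation
\[
a_{T,i}v_i+a_{T,j}v_j+a_{T,k}v_k=0,\qquad a_{T,i}^m=a_{T,j}^m=a_{T,k}^m=1 .
\]
\end{maintheorem}

For the Hesse configuration the coefficients are cube roots of unity. For the example over $\F_{11}$ they are fifth roots of unity. Theorem~\ref{B} implies that the realizations of a Steiner triple system are parametrized by finitely many open subsets of Grassmannians (Corollary~\ref{moduli}).

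Call $S$ \emph{standard} if, for suitable representatives, one of the following holds:
\begin{itemize}
\item $\chr K=2$ and $\{v_i\}\cup\{0\}$ is an additive subgroup of $K^3$;
\item $\chr K=3$ and $\{v_i\}$ is a coset of an additive subgroup of $K^3$.
\end{itemize}
These are projections of projective spaces over $\F_2$ and of affine spaces over $\F_3$, as in the two known families. Our third theorem says that over a finitely generated field they are the only obstruction to finiteness.

\begin{maintheorem}\label{C}
For every prime power $q$ there is a number $n_0(q)$ with the following property. If $K\supseteq\F_q$ is a field all of whose roots of unity lie in $\F_q$, then every triple configuration over $K$ with at least $n_0(q)$ points is standard.

Consequently, over any finitely generated field, the non-standard triple configurations have only finitely many combinatorial types.
\end{maintheorem}

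\subsection*{Method}
The proofs of Theorems \ref{A} and \ref{B} are self-contained. For Theorem~\ref{B}, products of Menelaus type show that in the group generated by the normalized coefficients every element is a square. A finitely generated abelian group with this property is finite of odd order.

Over $\C$ the coefficients therefore have modulus one. We then exhibit an energy whose sum over each block is nonnegative, and whose total is nonpositive for a suitable Hermitian metric. Equality forces $n=9$. The metric comes from a Kempf--Ness minimization \cite{KN}, and the upper bound is Welch's inequality \cite{Wel}. Related normalizations were used for Sylvester--Gallai problems in \cite{BDWY,DSW} and for line arrangements in \cite{dB}.

Theorem~\ref{C} combines Theorem~\ref{B} with standard results of additive combinatorics, which are stated in Section~\ref{sec:p}.

\section{The coefficients are roots of unity}\label{sec:roots}

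Let $S$ be a triple configuration over $K$. Each block $T$ satisfies a relation $\sum_{i\in T}a_{T,i}v_i=0$, unique up to a scalar. Its three coefficients are nonzero, because the three points are distinct. For $i\ne x$ put
\[
a(i,x)=a_{T,x},\qquad\text{where $T$ is the block containing $i$ and $x$.}
\]

Fix a base point $b\in S$, and mark one point in each block not containing $b$. The blocks through $b$ partition $S\setminus\{b\}$ into pairs. We can therefore rescale the vectors $v_x$ with $x\ne b$, and the relations, so that:
\begin{itemize}
\item[(N1)] $a_{T,i}=1$ for all $i\in T$, if $b\in T$;
\item[(N2)] $a_{T,i}=1$ for the marked point $i$ of $T$, if $b\notin T$.
\end{itemize}
We call this the \emph{normalization at $b$}. It determines the coefficients uniquely, and the vectors up to one common scalar.

For $x\neq i$ let $\sigma_i(x)$ be the third point of the block through $i$ and $x$. Let $i,j$ be distinct points of a block $T$. Then $\sigma_i$ and $\sigma_j$ restrict to involutions of $S\setminus T$ without fixed points. A union of two perfect matchings is a bipartite graph. So we can choose a function $\varepsilon_{ij}\colon S\setminus T\to\{\pm1\}$ with
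\[
\varepsilon_{ij}(\sigma_i x)=\varepsilon_{ij}(\sigma_j x)=-\varepsilon_{ij}(x).
\]
This choice involves only the Steiner triple system.

\begin{lemma}\label{product}
For distinct points $i,j$ of a block $T$,
\begin{equation}\label{eq:product}
\prod_{x\in S\setminus T}\left(\frac{a(i,x)}{a(j,x)}\right)^{\varepsilon_{ij}(x)}=1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be a linear form defining the line through $T$. This line contains no other point of $S$, so $\varphi(v_x)\neq0$ for $x\notin T$. Apply $\varphi$ to the relation of the block $\{i,x,y\}$, where $x\notin T$ and $y=\sigma_ix$. This gives
\[
a(i,x)\varphi(v_x)=-a(i,y)\varphi(v_y).
\]
The set $S\setminus T$ splits into $(n-3)/2$ such pairs $\{x,y\}$, and $\varepsilon_{ij}$ takes both signs on each pair. Hence
\[
\prod_{x\in S\setminus T}\bigl(a(i,x)\varphi(v_x)\bigr)^{\varepsilon_{ij}(x)}=(-1)^{(n-3)/2}.
\]
Pairing the points by $\sigma_j$ gives the same identity with $a(j,x)$ in place of $a(i,x)$. Divide one identity by the other.
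\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\Gamma$ be the abstract abelian group, written multiplicatively, with generators $a_{T,i}$ and relations (N1), (N2) and \eqref{eq:product}. It is defined from the Steiner triple system and our combinatorial choices alone. By Lemma~\ref{product}, the normalized coefficients of any realization define a homomorphism $\Gamma\to K^*$. It suffices to show that $\Gamma$ is finite of odd order, since we can then take $m=|\Gamma|$.

Write $\equiv$ for equality in $\Gamma/\Gamma^2$, and put $c_i=\prod_{x\ne i}a(i,x)\in\Gamma$. In $\Gamma/\Gamma^2$ the signs of the exponents in \eqref{eq:product} do not matter. So for a block $T=\{i,j,k\}$,
\[
1\equiv\prod_{x\in S\setminus T}\frac{a(i,x)}{a(j,x)}
=\frac{c_i/(a_{T,j}a_{T,k})}{c_j/(a_{T,i}a_{T,k})}
=\frac{c_i\,a_{T,i}}{c_j\,a_{T,j}} .
\]
Taking $j=b$ and using (N1), we get $c_i\equiv c_b$ for every $i$. The same formula now gives $a_{T,i}\equiv a_{T,j}$ for every block $T$ and all $i,j\in T$. Each block has a coefficient equal to $1$, so every generator is trivial in $\Gamma/\Gamma^2$.

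Thus $\Gamma=\Gamma^2$. Since $\Gamma$ is a finitely generated abelian group, it is finite of odd order.
\end{proof}

We record three consequences. They are not needed for Theorem~\ref{A}.

\begin{corollary}\label{menelaus}
For non-collinear $i,j,l\in S$, the element
\[
h(i,j,l)=\frac{a(i,j)}{a(j,i)}\cdot\frac{a(j,l)}{a(l,j)}\cdot\frac{a(l,i)}{a(i,l)}
\]
is independent of all scalings and is a root of unity of odd order. If $\chr K\ne2$, the third points on the three sides of a triangle in $S$ are never collinear; that is, $S$ contains no Pasch configuration.
\end{corollary}

\begin{proof}
A factor introduced by rescaling a vector or a relation cancels in $h$. So the first claim follows from Theorem~\ref{B}. The third point on the side $ij$ is represented by $v_i+\frac{a(i,j)}{a(j,i)}v_j$, and cyclically for the other sides. In the basis $v_i,v_j,v_l$ these three vectors have determinant $1+h(i,j,l)$. Finally, $-1$ has odd order only in characteristic $2$.
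\end{proof}

\begin{corollary}\label{moduli}
Fix a field $K$ and a Steiner triple system of order $n>3$. There are finitely many matrices $A$, whose nonzero entries are roots of unity of odd order, such that the labelled realizations of the system in $\PP^2(K)$, up to projective equivalence, correspond bijectively to the $K$-points of a disjoint union of Zariski open subsets of the Grassmannians $\mathrm{Gr}(3,\ker A)$.
\end{corollary}

\begin{proof}
Let $A=(a_{T,i})$ be the block-by-point matrix of normalized coefficients, with $a_{T,i}=0$ for $i\notin T$. It is a projective invariant, and the proof of Theorem~\ref{B} leaves finitely many possibilities for it. The rows of the $3\times n$ matrix $(v_i)$ span a $3$-dimensional subspace of $\ker A\subset K^n$. Giving this subspace is the same as giving the vectors up to $\mathrm{GL}_3(K)$. Conversely, a $3$-dimensional subspace of $\ker A$ yields a realization exactly when its Pl\"ucker coordinates are nonzero at all triples that are not blocks. That realization has normalized matrix $A$.
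\end{proof}

\begin{corollary}\label{plain}
Suppose that $v_i+v_j+v_k=0$ for every block $\{i,j,k\}$. Then $S$ is standard. In particular, if $1$ is the only root of unity of odd order in $K$, every triple configuration over $K$ is standard.
\end{corollary}

\begin{proof}
Let $i,j$ be distinct points of a block $T$. The permutation $\sigma_j\sigma_i$ of $S\setminus T$ acts on representatives by $v_x\mapsto v_x+(v_i-v_j)$. Fix $x\notin T$. As $t$ runs through the image of $\mathbb Z$ in $K$, the vectors $v_x+t(v_i-v_j)$ represent distinct collinear points of $S$. Hence $\chr K$ is $2$ or $3$.

In characteristic $2$ the set $\{v_i\}\cup\{0\}$ is closed under addition. In characteristic $3$ the set $\{v_i\}$ contains the affine $\F_3$-line through any two of its elements, so it is an affine subspace over $\F_3$. The last assertion follows from Theorem~\ref{B}.
\end{proof}

\section{Characteristic zero}

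Give $\C^3$ its standard Hermitian inner product, and define
\[
E(u,v)=\bigl(\|u\|^2\|v\|^2-|\ip uv|^2\bigr)\bigl(4|\ip uv|^2-\|u\|^2\|v\|^2\bigr).
\]
This function is symmetric and satisfies $E(u,u)=0$. It does not change when $u$ or $v$ is multiplied by a scalar of modulus one.

\begin{lemma}\label{local}
Let $u_1,u_2,u_3\in\C^3$ be pairwise linearly independent, with $u_1+u_2+u_3=0$. Then
\[
E(u_1,u_2)+E(u_1,u_3)+E(u_2,u_3)\ge0 .
\]
If equality holds, the three vectors have the same norm, and $|\ip{u_i}{u_j}|^2=\frac14\|u_i\|^2\|u_j\|^2$ for $i\neq j$.
\end{lemma}

\begin{proof}
Put $r_i=\|u_i\|^2$ and
\[
e=r_1r_2+r_1r_3+r_2r_3,\qquad f=r_1^2+r_2^2+r_3^2,\qquad s=\operatorname{Im}\ip{u_1}{u_2}.
\]
Since $u_1\wedge u_2=u_2\wedge u_3=u_3\wedge u_1$, the Gram determinant
\[
\Delta=r_ir_j-|\ip{u_i}{u_j}|^2>0
\]
is the same for all three pairs. We have $2\operatorname{Re}\ip{u_1}{u_2}=r_3-r_1-r_2$, so
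\[
4\Delta=4r_1r_2-(r_3-r_1-r_2)^2-4s^2=2e-f-4s^2 .
\]
Also $E(u_i,u_j)=\Delta(3r_ir_j-4\Delta)$. Therefore
\[
\sum_{i<j}E(u_i,u_j)=3\Delta(e-4\Delta)=3\Delta(f-e+4s^2)
=3\Delta\Bigl(\tfrac12\sum_{i<j}(r_i-r_j)^2+4s^2\Bigr)\ge0 .
\]
Equality forces $r_1=r_2=r_3=r$ and $s=0$. Then $\Delta=\frac34r^2$, so $|\ip{u_i}{u_j}|^2=\frac14r^2$ for all $i\ne j$.
\end{proof}

\begin{lemma}\label{global}
Let $v_1,\dots,v_n$ span $\C^3$. After applying one invertible linear map to all the $v_i$, we have
\begin{equation}\label{eq:frame}
\sum_i\|v_i\|^4=1,\qquad \sum_{i,j}\|v_i\|^2\|v_j\|^2|\ip{v_i}{v_j}|^2=\frac13,
\end{equation}
and
\begin{equation}\label{eq:global}
\sum_{i,j}E(v_i,v_j)\le0 .
\end{equation}
The double sums run over all ordered pairs, including $i=j$.
\end{lemma}

\begin{proof}
Since the $v_i$ span, $g\mapsto(\sum_i\|gv_i\|^4)^{1/4}$ is a norm on the space of $3\times3$ matrices. It attains a minimum on the closed set $\mathrm{SL}_3(\C)$. Replace each $v_i$ by $gv_i$, where $g$ is a minimizer, and put
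\[
M_1=\sum_i\|v_i\|^2\,v_iv_i^* .
\]
For every traceless Hermitian matrix $H$,
\[
0=\frac{d}{dt}\Big|_{t=0}\sum_i\|e^{tH}v_i\|^4=4\tr(HM_1).
\]
So the Hermitian matrix $M_1$ is scalar. Multiply all the vectors by one positive number so that $\tr M_1=\sum_i\|v_i\|^4=1$. Then $M_1=\frac13I$. The second sum in \eqref{eq:frame} equals $\tr M_1^2=\frac13$.

Next consider the Hermitian operator
\[
M_2=\sum_i(v_i\otimes v_i)(v_i\otimes v_i)^*
\]
on the $6$-dimensional space of symmetric tensors in $\C^3\otimes\C^3$. Its trace is $\sum_i\|v_i\|^4=1$. The Cauchy--Schwarz inequality for its eigenvalues gives Welch's bound
\[
\sum_{i,j}|\ip{v_i}{v_j}|^4=\tr M_2^2\ge\frac16 .
\]
Since $E(u,v)=5\|u\|^2\|v\|^2|\ip uv|^2-\|u\|^4\|v\|^4-4|\ip uv|^4$, we obtain
\[
\sum_{i,j}E(v_i,v_j)\le\frac53-1-\frac46=0.\qedhere
\]
\end{proof}

\begin{proposition}\label{nine}
A triple configuration over a field of characteristic zero has nine points.
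\end{proposition}

\begin{proof}
The coordinates of the points generate a field that embeds in $\C$, so we may assume $K=\C$. Choose representatives as in Theorem~\ref{B}. Then $|a_{T,i}|=1$ for all $i\in T$. Apply the linear map from Lemma~\ref{global}; it preserves the relations.

For each block $T$, the vectors $u_i=a_{T,i}v_i$ with $i\in T$ sum to zero, and $E(u_i,u_j)=E(v_i,v_j)$. Every pair of distinct points lies in exactly one block. So \eqref{eq:global} and Lemma~\ref{local} give
\[
0\ \ge\ \sum_{i,j}E(v_i,v_j)\ =\ 2\sum_T\ \sum_{\{i,j\}\subset T}E(v_i,v_j)\ \ge\ 0 .
\]
Hence equality holds in Lemma~\ref{local} for every block. All the $v_i$ therefore have the same norm, and $\|v_i\|^4=1/n$ by \eqref{eq:frame}. Moreover $|\ip{v_i}{v_j}|^2=1/(4n)$ for $i\ne j$. The second identity in \eqref{eq:frame} becomes
\[
\frac13=\frac{n}{n^2}+\frac{n(n-1)}{4n^2}=\frac{n+3}{4n}.
\]
Thus $n=9$.
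\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
If the lines are concurrent, there are three of them. Otherwise they are dual to a triple configuration $S$, and $|S|=9$ by Proposition~\ref{nine}. The rest of the argument is classical, and we include it for completeness.

Each point lies on four blocks. So a point outside a block $T_1$ lies on exactly one block disjoint from $T_1$. Hence $S$ is a disjoint union of three blocks $T_1,T_2,T_3$. The line through a point of $T_1$ and a point of $T_2$ has its third point in $T_3$. No point of $S$ lies on two of the lines spanned by the $T_i$.

Suppose these three lines are concurrent. In suitable coordinates, the points of the three blocks are $(1:0:x)$, $(0:1:y)$ and $(-1:-1:z)$, where $x,y,z$ run through three-element sets $X,Y,Z\subset K$. Three such points are collinear exactly when $x+y+z=0$. So $X+y=-Z$ for all $y\in Y$. Then $X$ is invariant under a nonzero translation, which is impossible in characteristic zero.

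We may therefore take the three lines to be the coordinate triangle. The points are then $(0:1:-x)$, $(-y:0:1)$ and $(1:-z:0)$, where $x,y,z$ run through three-element sets $X,Y,Z\subset K^*$. Collinearity now means $xyz=1$. After a diagonal change of coordinates, one collinear triple has $x=y=z=1$. For every $y\in Y$ we then have $Xy=Z^{-1}=X$. The stabilizer of $X$ in $K^*$ contains $Y$, and it is contained in $X$ because $1\in X$. Hence $X=Y=Z$ is a group of order three. The nine dual lines form the dual Hesse arrangement.
\end{proof}

\section{Positive characteristic}\label{sec:p}

We use two published results. The first combines the Balog--Szemer\'edi--Gowers theorem with Ruzsa's version of Freiman's theorem for groups of bounded exponent; see \cite[Chapters 2 and 5]{TV}. The second follows from the density Hales--Jewett theorem of Furstenberg and Katznelson \cite{FK}, because a combinatorial line is an affine line.

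\begin{itemize}
\item[(F1)] For every prime $p$ and $c>0$ there are $c_1,c_2>0$ with the following property. Let $X$ be a finite nonempty subset of an $\F_p$-vector space, with $x+y\in X$ for at least $c|X|^2$ pairs $(x,y)\in X^2$. Then some subgroup $H$ satisfies $|H\cap X|\ge c_1|X|$ and $|H|\le c_2|X|$.
\item[(F2)] Let $F_0$ be a finite field and $c>0$. If $H$ is a sufficiently large finite $F_0$-vector space, every subset of $H$ with at least $c|H|$ elements contains an affine $F_0$-line.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{C}]
Put $F=\F_q$ and $p=\chr F$. Suppose the first assertion fails. Then there is a sequence of non-standard configurations, over fields as in the statement, with $n\to\infty$. All asymptotic notation refers to this sequence, and we pass to subsequences freely. We write $\Omega(n)$ for a quantity bounded below by a positive constant times $n$.

By Theorem~\ref{B} we may assume that all block relations have coefficients in $F$. We rescale the $v_i$ only by elements of $F^*$, which preserves this property. We will show that for large $n$ the hypothesis of Corollary~\ref{plain} can be arranged. This gives a contradiction.

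\medskip\noindent
\emph{Step 1: after rescaling, all $v_i$ lie in an additive group $H$ with $|H|=O(n)$.}

Let $X=\bigcup_iF^*v_i$, so that $|X|=(q-1)n$. For all $i\ne j$ there is $\alpha\in F^*$ with $\alpha v_i+v_j\in X$. By (F1) there is a subgroup $H\subset K^3$ of size $O(n)$ that contains $\Omega(n)$ elements of $X$. After rescaling, $v_j\in H$ for all $j$ in a set $J$ of size $\Omega(n)$.

Fix $i\in S$. By the pigeonhole principle, a single $\alpha_i\in F^*$ satisfies $\alpha_iv_i+v_j\in X$ for at least $(|J|-1)/q$ indices $j\in J$. So the coset $\alpha_iv_i+H$ contains at least $(|J|-1)/q$ elements of $X$. Only $O(1)$ cosets of $H$ can contain that many. Since $K^3$ has exponent $p$, these cosets and $H$ generate a group of size $O(n)$. Replace $H$ by this group and each $v_i$ by $\alpha_iv_i$.

\medskip\noindent
\emph{Step 2: after rescaling again, all but $o(n^2)$ blocks satisfy $v_i+v_j+v_k=0$.}

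Pass to a subsequence on which, for each $\lambda\in F$, the index $[H+\lambda H:H]$ is bounded or tends to infinity. Let $F_0$ be the set of $\lambda$ for which it is bounded. Thus $\lambda\in F_0$ exactly when $\lambda H$ is covered by $O(1)$ cosets of $H$. This condition holds for $0$ and $1$ and is preserved by sums and products. So $F_0$ is a subfield of $F$. For $\lambda\in F\setminus F_0$ we have
\begin{equation}\label{eq:small}
|H\cap\lambda H|=\frac{|H|^2}{|H+\lambda H|}=o(n).
\end{equation}
Replace $H$ by $\sum_{\lambda\in F_0}\lambda H$. This group contains the old one with bounded index, so \eqref{eq:small} remains true. Now $H$ is an $F_0$-vector space of size $O(n)$.

By (F2), for large $n$ the set $\{v_i\}$ contains an affine $F_0$-line. Its elements represent $|F_0|$ distinct collinear points of $S$. Hence $|F_0|\le3$ and $F_0^*\subseteq\{\pm1\}$.

Call a block \emph{irregular} if some ratio of its coefficients lies outside $F_0$. Such a block can be labelled so that $v_k=\alpha v_i+\beta v_j$, with $\alpha\in F$ and $\beta\in F\setminus F_0$. For fixed $i,\alpha,\beta$, the possible vectors $v_j$ lie in one coset of $H\cap\beta^{-1}H$. By \eqref{eq:small}, there are $o(n^2)$ irregular blocks. So $o(n^3)$ triangles have an irregular side, and some point $b$ is a vertex of only $o(n^2)$ of them.

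If the triangle $b,i,j$ has no irregular side, then $h(b,i,j)\in F_0^*\subseteq\{\pm1\}$. By Corollary~\ref{menelaus} this element has odd order, so it equals $1$. Now pass to the normalization at $b$. There $h(b,i,j)=a(i,j)/a(j,i)$. Hence all but $o(n^2)$ blocks have three equal coefficients. We keep these representatives and put $Y=\{v_i:i\in S\}$.

\medskip\noindent
\emph{Step 3: there is a coset $C$ of a finite additive group such that $|Y\sd C|=o(n)$ and $-x-y\in C$ for all $x,y\in C$.}

This is a standard stability argument. By Step 2 there are $\delta=o(1)$ and $Y'\subseteq Y$, with $|Y'|\ge(1-\delta)n$, such that
\[
|Y\sd(-x-Y)|\le\delta n\qquad\text{for all }x\in Y'.
\]
The function $d(u)=|Y\sd(Y+u)|$ is subadditive, and it is at most $2\delta n$ on $U=Y'-Y'$. Conversely, if $d(u)\le4\delta n$, then $|Y'\cap(Y'+u)|\ge(1-4\delta)n>0$, so $u\in U$. Thus $U$ is closed under addition and is a finite group.

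Each $u\in U$ satisfies $|Y\cap(Y+u)|\ge(1-\delta)n$, while $\sum_{u\in K^3}|Y\cap(Y+u)|=n^2$. So $|U|\le n/(1-\delta)$. The coset $C$ of $U$ containing $Y'$ therefore satisfies $|Y\sd C|=o(n)$. For $x\in Y'$, the cosets $C$ and $-x-C$ both differ from $Y$ in $o(n)$ elements, so they are equal. Hence $-C-C=C$.

\medskip\noindent
\emph{Step 4: removing the exceptions.}

Take $n$ so large that $q^2|Y\sd C|+1<n$. Let $c\in K^3$ be any nonzero vector. The maps $x\mapsto\alpha c+\beta x$, with $\alpha\in F$ and $\beta\in F^*$, are injective, and at most one element of $Y$ lies in $Kc$. So there is $x\in Y\setminus Kc$ that none of these maps sends into $Y\sd C$. With $P=Fc+Fx$, this means
\begin{equation}\label{eq:agree}
Y\cap(P\setminus Fc)=C\cap(P\setminus Fc).
\end{equation}
If $P$ contains at least two elements of $Y$, then it contains exactly three, because the block relations have coefficients in $F$. We use this construction twice.

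(a) \emph{For each $i\in S$, the set $F^*v_i$ contains exactly one element of $C$.} Take $c=v_i$. Then $Y\cap P=\{c,x,y\}$ for some $y$, and the set in \eqref{eq:agree} is $\{x,y\}$. The vector $-x-y$ lies in $C\cap P$. It differs from $0$, $x$ and $y$, since $x$ and $y$ are independent. So it lies in $F^*c$. Conversely, let $c'\in F^*c\cap C$. Then $-c'-x$ lies in $C\cap(P\setminus Fc)$ and differs from $x$. So it equals $y$, and $c'=-x-y$.

(b) \emph{Every nonzero $c\in C$ lies in $F^*v_i$ for some $i\in S$.} The map $u\mapsto-c-u$ is an involution of $C\cap(P\setminus Fc)$. It has no fixed point, since $c$ and $u$ are independent. So the set in \eqref{eq:agree}, which contains $x$, has positive even size. It follows that $Y\cap P$ has three elements, and one of them lies in $Fc$.

Finally, replace each $v_i$ by the unique element of $F^*v_i\cap C$. Let $\{i,j,k\}$ be a block. The vector $-v_i-v_j$ is a nonzero element of $C$. By (b) and (a), it equals $v_l$ for some $l\in S$. The point $l$ is collinear with $i$ and $j$ and differs from both, so $l=k$. By Corollary~\ref{plain} the configuration is standard. This contradiction proves the first assertion.

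\medskip
In a finitely generated field of characteristic $p$, the elements algebraic over $\F_p$ form a finite field, so the first assertion applies. In characteristic zero, Theorem~\ref{A} applies. This proves the second assertion.
\end{proof}

\subsection*{What remains open}
The bound $n_0(q)$ depends on $q$. So Theorem~\ref{C} does not exclude an infinite sequence of sporadic examples whose coefficients generate larger and larger finite fields. Also, the proof of Theorem~\ref{B} uses the complete absence of double points. It does not determine the maximal number of triple points of $n$ complex lines.

\end{document}
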